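\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Question}[Theorem]{Question}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\defn}[1]{\textbf{\textit{#1}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbf{P}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}

\title[Expanders Joined by Wires]{A $p$-Liouville Manifold with a\\ Non-Liouville Bi-Lipschitz Copy: Expanders Joined by Wires}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Liouville property for harmonic functions is known to be unstable under bi-Lipschitz changes of metric. We prove that it is unstable for $p$-harmonic functions for every $1<p<\infty$, on graphs and on manifolds of every dimension $n\ge2$. Taking $p=n$ shows that the existence of nonconstant bounded $n$-harmonic functions, which is a conformal invariant, is not a quasiconformal invariant. The distortion may be arbitrarily small and the exponent of volume growth is optimal. We also show that the sets of exponents for which a manifold can be $p$-Liouville are exactly the $G_\delta$ sets, and that all of them occur in one bi-Lipschitz class.
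\end{abstract}

\maketitle

\section{Introduction}

Moser's Harnack inequality \cite{Moser} shows that Liouville's theorem on $\R^n$ survives every bi-Lipschitz change of the metric. On general manifolds, this robustness is lost. T.~Lyons \cite{Lyons} constructed two bi-Lipschitz equivalent surfaces, of which one has no nonconstant positive harmonic function and the other has a nonconstant bounded one. Since harmonic functions on surfaces are conformally invariant, it follows that the Liouville property of a Riemann surface is not a quasiconformal invariant. Benjamini \cite{Benjamini} later gave examples of polynomial volume growth.

In dimension $n\ge3$, the conformally invariant equation is the $n$-Laplace equation. This is one reason why the classification of Riemann surfaces has been extended to $p$-harmonic functions on manifolds \cite{HR} and on metric measure spaces \cite{BBS}. A space is called \defn{$p$-Liouville} if all its bounded $p$-harmonic functions are constant, and \defn{strongly $p$-Liouville} if all its positive ones are. Several neighbouring properties are known to be stable. These include $p$-parabolicity and the absence of nonconstant $p$-harmonic functions of finite energy; see Holopainen \cite{Holopainen} and Holopainen and Soardi \cite{HS1}. The strong $p$-Liouville property also follows from stable hypotheses, namely, volume doubling and a Poincar\'e inequality \cite{HS2,CHS}. These results leave the following question, for which we know of no earlier answer for any $p\ne2$.

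\begin{Question}\label{q.main}
Let $p\ne2$. Are the $p$-Liouville and strong $p$-Liouville properties preserved by bi-Lipschitz changes of a Riemannian metric, or by rough isometries of graphs of bounded degree? When $p=n\ge3$, are they preserved by quasiconformal maps of $n$-manifolds?
\end{Question}

The counterexamples for $p=2$ rely on representing harmonic functions by a Markov process. No such representation is available in general. Indeed, for $p\ne2$, the boundary of the half-plane is a finite union of sets of $p$-harmonic measure zero \cite{LMW}, and there are similar phenomena on trees \cite{KLW}. Thus, the main difficulty is to prove a nonlinear Liouville theorem by an argument that is sensitive to small changes of the metric.

We answer every part of Question \ref{q.main} in the negative. In each dimension $n\ge2$, we construct a complete manifold $(M,g)$ of bounded geometry that is strongly $p$-Liouville for all $p\in(1,\infty)$. For every $\epsilon>0$, it has a metric $g'$ with $g\le g'\le(1+\epsilon)g$ that is $p$-Liouville for no $p$. More generally, $g'$ may be chosen so that the set of $p$ for which it is $p$-Liouville is any prescribed $G_\delta$ subset of $(1,\infty)$, such as $\{2\}$, the complement of $\{2\}$, or the set of irrational exponents. There are corresponding examples among graphs. See Theorem \ref{t.main} and Corollaries \ref{c.manifolds} and \ref{c.graphs}.

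These results are sharp in two ways. The set of exponents for which a space is $p$-Liouville is always a $G_\delta$ set (Proposition \ref{p.gdelta}). Also, for each $D>1$, we may arrange that balls about a fixed point have volume $O(r^D)$, and the conclusions then hold for all $p<D$. For $p\ge D$, such growth forces the strong $p$-Liouville property (Proposition \ref{p.parabolic}).

Our spaces consist of large expanders joined by bundles of long wires. A positive $p$-harmonic function is almost constant on each expander, and its value there is almost entirely decided by just two of the bundles. A weighted $p$-mean of two numbers, unlike one of three numbers, is a linear function of those numbers. The equation therefore becomes linear at infinity, where it describes a random walk on $\Z$. The idea of using a small bias to change a law of large numbers comes from \cite{Lyons,Benjamini}. Expanders were used to force the Liouville property for $p=2$ by Benjamini and Kozma \cite{BK}.

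Section \ref{s.notation} defines the spaces and the associated walk. In Section \ref{s.estimates}, we prove that the walk governs the positive $p$-harmonic functions. In Section \ref{s.drift}, we analyse the walk and deduce the main theorem. Section \ref{s.optimal} proves the sharpness statements. Our examples have infinite topological type and are far from homogeneous, so they do not decide Question \ref{q.main} within the class of Cayley graphs or of metrics on $\R^n$.

\section{Notation and Construction}\label{s.notation}

For $1<p<\infty$, write
\[
s:=\frac1{p-1}\quad\text{and}\quad \phi(t):=|t|^{p-1}\sgn t .
\]
A continuous function $u\in W^{1,p}_{\rm loc}$ on a Riemannian $n$-manifold is \defn{$p$-harmonic} if
\begin{equation}\label{e.weak}
\int|\nabla u|^{p-2}\langle\nabla u,\nabla\chi\rangle=0
\end{equation}
for every Lipschitz $\chi$ of compact support. The \defn{energy} of $u$ is $\int|\nabla u|^p$. By \defn{bounded geometry}, we mean bounded curvature and positive injectivity radius.

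A \defn{network} is a connected, locally finite graph with positive conductances $c$ on its edges. A function on its vertices is $p$-harmonic if $\sum_{y\sim x}c(x,y)\,\phi\bigl(u(y)-u(x)\bigr)=0$ for every $x$. If we replace each edge by a unit interval carrying $c$ times Lebesgue measure, then the solutions of \eqref{e.weak} are precisely the piecewise linear extensions of these functions. We refer to this setting as the case $n=1$, which allows us to treat networks and manifolds together.

A \defn{region} is a compact, connected $n$-dimensional submanifold with nonempty smooth boundary or, if $n=1$, a finite connected union of edges with nonempty boundary. A \defn{solution} on a region is a continuous $W^{1,p}$ function that is $p$-harmonic in the interior. We use the following standard facts. For manifolds, see \cite{Serrin} and \cite[Chapters 3, 5, and 6]{HKM}; for networks, they are elementary.
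\begin{itemize}
\item Locally constant boundary values on a region extend to a solution. A solution satisfies \eqref{e.weak} for all continuous $\chi\in W^{1,p}$ that vanish on the boundary, and adding such a $\chi$ cannot decrease its energy.
\item (Comparison.) If two solutions satisfy $u\le u'$ on the boundary, then $u\le u'$ throughout.
\item If $K$ is a compact subset of a bounded, connected open set $\Omega$, then there is a constant $C$ such that every $p$-harmonic $u$ on $\Omega$ satisfies $\max_K u_+\le C\|u_+\|_{L^p(\Omega)}$. If $u>0$, then also $\max_Ku\le C\min_Ku$ (Harnack's inequality).
\item A uniformly bounded sequence of $p$-harmonic functions has a subsequence that converges locally uniformly to a $p$-harmonic function.
\end{itemize}

Our spaces are modelled on a slowly widening strip.

\begin{Definition}\label{d.skeleton}
For $i\ge0$, let $W_i:=\lfloor i^{1/5}\rfloor$ and
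\[
V_i:=\bigl\{(i,j): j\in\Z,\ |j|\le W_i,\ j\equiv i\!\!\pmod 2\bigr\}.
\]
The \defn{skeleton} is $V:=\bigcup_iV_i$, and $V_i$ is its \defn{level} $i$. The levels $i$ with $W_i=w$ form \defn{plateau} $w$. Each $v=(i,j)$ has two \defn{successors}, $v_+$ and $v_-$. We set $v_\pm:=(i+1,j\pm1)$ if this point belongs to $V_{i+1}$. Otherwise, we call the move \defn{blocked} and set $v_\pm:=(i+1,j\mp1)$.
\end{Definition}

Every point of $V$ other than the root $(0,0)$ arises as a successor at least once and at most four times.

Fix $D\in(1,\infty]$. The lengths and numbers of wires will be
\[
L_i:=2^{i^3}\quad\text{and}\quad
N_i:=\begin{cases}
2\bigl\lceil L_{i-1}^{D-1}/i^2\bigr\rceil&\text{if }D<\infty,\\[2pt]
2^{1+\lfloor i^{7/2}\rfloor}&\text{if }D=\infty,
\end{cases}
\]
with $N_0:=2$. In both cases, $N_i$ is even, eventually increasing, and satisfies
\begin{equation}\label{e.size}
\log N_i=O(i^{7/2}).
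\end{equation}
If $p<D$, then for some $\lambda>0$ and all large $i$,
\begin{equation}\label{e.gamma}
\gamma_i:=\frac{N_{i-1}L_{i-1}^{1-p}}{N_iL_i^{1-p}}\le e^{-\lambda i^2}.
\end{equation}
Indeed, $\log_2\gamma_i=-3(D-p)i^2+O(i)$ if $D<\infty$, while $\log_2\gamma_i=-\frac72i^{5/2}+O(i^2)$ if $D=\infty$.

There is a constant $\kappa>0$ such that for every even $m\ge4$, some connected $3$-regular graph on $m$ vertices has the following property:
\begin{equation}\label{e.expander}
\text{every set $A$ of at most $3m/4$ vertices has at least $\kappa|A|$ neighbours outside $A$.}
\end{equation}
This follows from the uniform edge expansion of random $3$-regular graphs \cite{Bollobas}. Fix one such graph for each $m$. Its diameter is $O(\log m)$.

For $n\ge2$, let $\Sigma$ be the round $(n-1)$-sphere of volume $1$. Remove four points from the round $n$-sphere, and change the metric conformally so that each puncture becomes a cylinder $\Sigma\times[0,\infty)$. Cutting each cylinder at length $1$ leaves a compact manifold $Q$ with four boundary components, each identified with $\Sigma$. We call one of them the \defn{port}. For $n=1$, let $\Sigma$ be a point and let $Q$ be a tripod with legs of length $1/2$, whose centre is its port.

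\begin{Definition}\label{d.space}
For each $v\in V_i$ and each sign, take a \defn{bundle} of $N_i$ copies of $[0,L_i]\times\Sigma$, called \defn{wires}, directed from $v$ to $v_\pm$. Let $m_v$ be the number of wires that begin or end at $v$. Form the \defn{hub} $H_v$ from the chosen graph on $m_v$ vertices by replacing each vertex $x$ with a copy $Q_x$ of $Q$, called a \defn{cell}. Cells at adjacent vertices are glued along boundary components other than their ports. Finally, glue each end of each wire to its own port in the appropriate hub. The resulting space is denoted by $M$.

The \defn{star} $U_v$ is the union of $H_v$ and all wires attached to it. The union of the stars of all points at levels less than $k$ is denoted by $\Omega_k$.
\end{Definition}

For $n=1$, the space $M$ is a graph of maximum degree $4$. For $n\ge2$, it is a complete, connected, locally conformally flat manifold of bounded geometry, whose metric we denote by $g$. We will perturb only the wires. Fix $b>1$.

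\begin{Definition}\label{d.profile}
A \defn{profile} assigns to each bundle leaving level $i$ a function $c\colon[0,L_i]\to[1,b^3]$ that equals $1$ on the first and last unit intervals. If $n=1$, then $c$ is required to be constant on each edge, and gives the conductances along every wire of the bundle. If $n\ge2$, then $c$ is required to be smooth, and every wire of the bundle receives the metric $d\tau^2+c(\tau)^{2/(n-1)}g_\Sigma$. We write $M_c$ for the perturbed space. The \defn{resistance} of each of these wires is
\[
R:=\int_0^{L_i}c(\tau)^{-s}\,d\tau\ \in\ [b^{-3s}L_i,\,L_i].
\]
\end{Definition}

In all dimensions, the cross-section of a wire at $\tau$ has measure $c(\tau)$. Hence the function
\begin{equation}\label{e.rho}
\rho(\tau):=\frac1R\int_0^\tau c(t)^{-s}\,dt
\end{equation}
is a solution on the wire. It increases from $0$ to $1$, has slope at most $1/R$, and has energy $R^{1-p}$. When working in a star $U_v$, we measure $\tau$ from $H_v$ on every wire, whatever the direction of that wire.

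\begin{Definition}\label{d.walk}
Let $R_\pm(v)$ be the resistance of the wires from $v$ to $v_\pm$. The \defn{skeleton walk} moves from $v$ to $v_\pm$ with probability
\[
q_\pm(v):=\frac{1/R_\pm(v)}{1/R_+(v)+1/R_-(v)}.
\]
A function $h$ on $V$ is \defn{harmonic} if $h(v)=q_+(v)h(v_+)+q_-(v)h(v_-)$ for all $v$.
\end{Definition}

This walk depends on both the profile and $p$. Its transition probabilities satisfy $q_\pm(v)\ge q_0:=b^{-3s}/2$.

\begin{Proposition}\label{p.volume}
If $D<\infty$, then the ball of radius $r$ about a fixed point of $M_c$ has volume $O(r^D)$.
\end{Proposition}

\begin{proof}
We may take the centre in the root hub. Suppose that $L_{i-1}\le r<L_i$. The ball then meets only hubs at levels at most $i$ and the wires leaving them. There are $O(i^2N_i)$ such wires, and those hubs contain $O(i^2N_i)$ cells. Each wire contributes volume $O(r)$. It remains to note that $i^2N_i=O(L_{i-1}^{D-1})=O(r^{D-1})$.
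\end{proof}

\section{Hubs and Wires: Basic Estimates}\label{s.estimates}

Throughout this section, we fix $p\in(1,D)$ and work in $M_c$ for an arbitrary profile. The letters $C$ and $\lambda$ denote positive constants that depend only on $n$, $p$, $b$, and $D$, as does the meaning of `large $i$'. Our aim is the following reduction to a linear problem.

\begin{Theorem}\label{t.linear}
For every positive $p$-harmonic function $u$ on $M_c$, there is a nonnegative harmonic function $h$ on $V$ such that
\begin{equation}\label{e.match}
\lim_{i\to\infty}\ \max_{v\in V_i}\ \max_{H_v}|u-h(v)|=0.
\end{equation}
Conversely, for every bounded harmonic function $h$ on $V$, there is a bounded $p$-harmonic function $u$ on $M_c$ that satisfies \eqref{e.match}. In either case, $u$ is constant if and only if $h$ is constant.
\end{Theorem}

The proof comes after three lemmas. The first says that a hub behaves like a single point. It is proved by a level-set iteration of De Giorgi type.

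\begin{Lemma}\label{l.hub}
There is $\lambda>0$ with the following property. If $i$ is large, $v\in V_i$, and $u$ is a solution on $U_v$ with $0\le u\le S$, then
\[
\osc_{H_v}u\le\alpha_iS,\quad\text{where }\alpha_i:=e^{-\lambda i^3}.
\]
\end{Lemma}

\begin{proof}
We may assume that $S=1$. Write $m:=m_v$ and $L:=L_{i-1}$, so that every wire of the star has length at least $L$.

Let $Q_x^*$ consist of the cell $Q_x$, its three neighbouring cells, and the first unit of the wire attached to $Q_x$. These sets have bounded overlap and finitely many isometry types, and $Q_x$ lies in the interior of $Q_x^*$. The local maximum estimate and the Poincar\'e inequality on $Q^*_x$ give
\begin{equation}\label{e.local1}
\Bigl(\osc_{Q_x}u\Bigr)^p\le C\int_{Q_x^*}|\nabla u|^p .
\end{equation}
In the same way, whenever $u\le t$ on some cell neighbouring $Q_x$,
\begin{equation}\label{e.local2}
\max_{Q_x}\,(u-t)_+^p\le C\int_{Q_x^*\cap\{u>t\}}|\nabla u|^p .
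\end{equation}

For $t\ge0$, let $A_t:=\{x:\max_{Q_x}u>t\}$. Let $\psi$ equal $t$ on $H_v$ and $t+\rho$ on each wire. Then $u\le\psi$ on the boundary of $U_v$, so the energy of $u$ is at most that of $\min(u,\psi)$. If $x\notin A_t$, then $u\le\psi$ at both ends of the wire attached to $Q_x$, and hence on that whole wire. Therefore,
\[
\int_{\{u>\psi\}}|\nabla u|^p\le\int_{\{u>\psi\}}|\nabla\psi|^p\le CL^{1-p}|A_t|.
\]
Put $\delta:=\Lambda L^{-(p-1)/p}$, where $\Lambda$ is a constant that we will take sufficiently large. On each $Q_x^*$, we have $\psi\le t+C/L\le t+\delta$. It follows that
\begin{equation}\label{e.energy}
\sum_x\int_{Q_x^*\cap\{u>t+\delta\}}|\nabla u|^p\le C\Lambda^{-p}\delta^p|A_t|,
\end{equation}
with $C$ independent of $\Lambda$.

Apply \eqref{e.local2} with $t+\delta$ in place of $t$. Together with \eqref{e.energy}, it shows that at most $C\Lambda^{-p}|A_t|$ vertices of $A_{t+2\delta}$ have a neighbour outside $A_t$. For $\Lambda$ large, there are thus at most $\kappa|A_t|/2$ such neighbours. If $|A_t|\le3m/4$, then \eqref{e.expander} yields
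\[
(1+\kappa)|A_{t+2\delta}|\le(1+\kappa/2)|A_t|.
\]
After $O(\log m)$ iterations, the set is empty. We have proved that
\begin{equation}\label{e.iterate}
|A_t|\le3m/4\quad\text{implies}\quad\max_{H_v}u\le t+C\delta\log m .
\end{equation}
All of this applies equally to $1-u$.

For large $i$, we have $\delta<1/2$. Adding the inequalities \eqref{e.energy} for $u$ and $1-u$ at $t=0$ then gives $\sum_x\int_{Q^*_x}|\nabla u|^p\le C\Lambda^{-p}\delta^pm$. By \eqref{e.local1}, if $\Lambda$ is large, then $u$ oscillates by more than $\delta$ on at most $m/4$ cells. Now let $t$ be a median of the numbers $\max_{Q_x}u$. Then $|A_t|\le m/2$, and at most $3m/4$ cells satisfy $\min_{Q_x}u<t-\delta$. Applying \eqref{e.iterate} to $u$ at height $t$ and to $1-u$ at height $1-t+\delta$, we obtain $\osc_{H_v}u\le C\delta\log m$. The result follows from \eqref{e.size} and $L=2^{(i-1)^3}$.
\end{proof}

Next, we estimate the current in a wire. The \defn{flux} of a solution $u$ on a wire is
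\[
\Phi(u):=\int|\nabla u|^{p-2}\langle\nabla u,\nabla\rho\rangle,
\]
where the integral is over that wire. By \eqref{e.weak}, we may replace $\rho$ here by any continuous $W^{1,p}$ function with the same boundary values. For constants $a$ and $d$, we have $\Phi(a+d\rho)=\phi(d/R)$.

\begin{Lemma}\label{l.flux}
Let $u$ be a solution on a wire of resistance $R$. If $u\le a$ on the end where $\rho=0$ and $u\ge a'$ on the other end, then $\Phi(u)\ge\phi\bigl((a'-a)/R\bigr)$.
\end{Lemma}

\begin{proof}
For $\eta>0$, let $f:=a+\eta+(a'-a-2\eta)\rho$. Then $u-f\le-\eta$ on the first end and $u-f\ge\eta$ on the second. Truncating $(u-f+\eta)/(2\eta)$ to $[0,1]$ thus gives a function with the boundary values of $\rho$. Using it to compute both fluxes, we find that
\[
\Phi(u)-\Phi(f)=\frac1{2\eta}\int_{\{|u-f|<\eta\}}\bigl\langle|\nabla u|^{p-2}\nabla u-|\nabla f|^{p-2}\nabla f,\ \nabla u-\nabla f\bigr\rangle .
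\]
The integrand is nonnegative because $\xi\mapsto|\xi|^p$ is convex. Now let $\eta\to0$.
\end{proof}

The next lemma is where it matters that each point of the skeleton has only two successors.

\begin{Lemma}\label{l.mean}
There is $\lambda>0$ with the following property. Let $i$ be large, let $v\in V_i$, and let $u$ be a solution on $U_v$ with $0\le u\le S$. Suppose that $a_+,a_-,\omega\in[0,S]$ and that, for each sign, $|u-a_\pm|\le\omega$ on the far ends of the wires from $v$ to $v_\pm$. Then on $H_v$,
\[
\bigl|u-q_+(v)a_+-q_-(v)a_-\bigr|\le\omega+\varepsilon_iS,\quad\text{where }\varepsilon_i:=e^{-\lambda i^2}.
\]
\end{Lemma}

\begin{proof}
Again, assume that $S=1$. Apply \eqref{e.weak} to the function that equals $1$ on $H_v$ and $1-\rho$ on each wire. This shows that the fluxes of $u$ through all wires of the star sum to zero.

Let $a$ be any value taken by $u$ on $H_v$, and put
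\[
y_\pm:=\frac{L_i}{R_\pm(v)}\,(a_\pm-a-\omega-\alpha_i).
\]
Note that $|y_\pm|\le C$. By Lemmas \ref{l.hub} and \ref{l.flux}, each of the $N_i$ wires from $v$ to $v_\pm$ has flux at least $L_i^{1-p}\phi(y_\pm)$. There are at most $4N_{i-1}$ other wires in the star. Since $0\le u\le1$, Lemma \ref{l.flux} shows that each of them has flux at least $-CL_{i-1}^{1-p}$. Hence
\[
\phi(y_+)+\phi(y_-)\le C\gamma_i .
\]
The function $\phi^{-1}$ is odd, increasing, and H\"older continuous with exponent $\min(1,s)$ on bounded sets. Therefore,
\[
y_+\le\phi^{-1}\bigl(\phi(-y_-)+C\gamma_i\bigr)\le-y_-+C\gamma_i^{\min(1,s)} .
\]
Dividing the resulting bound on $y_++y_-$ by $L_i/R_+(v)+L_i/R_-(v)\ge2$, we get
\[
q_+(v)a_++q_-(v)a_--a\le\omega+\alpha_i+C\gamma_i^{\min(1,s)} .
\]
The opposite bound follows by considering $1-u$. We conclude by \eqref{e.gamma}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.linear}]
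The errors in Lemma \ref{l.mean} decay faster than exponentially, so the main task is to show that a positive $p$-harmonic function grows at most exponentially with the level. We first prove this for its minima over hubs. We then rule out tall spikes, which would have to grow too quickly to be compatible with Harnack's inequality.

Let $u$ be positive and $p$-harmonic, and define
\[
S_i:=\max_{v\in V_i}\ \max_{H_v}u\quad\text{and}\quad B_i:=\max_{v\in V_i}\ \min_{H_v}u .
\]
By comparison, $u\le S_k$ on $\Omega_k$. In particular, $S_i$ is nondecreasing, and $u\le S_{i+1}$ on $U_v$ for $v\in V_i$.

Let $v\in V_i$ with $i$ large, and fix a sign. Let $f$ be the solution on $U_v$ that equals $1$ on the far ends of the bundle from $v$ to $v_\pm$ and equals $0$ on the rest of the boundary. Lemma \ref{l.mean} gives $f\ge q_0-\varepsilon_i\ge q_0/2$ on $H_v$. By comparison, $u\ge f\cdot\min_{H_{v_\pm}}u$ on $U_v$. Every point of $V_{i+1}$ is a successor, so $B_{i+1}\le KB_i$, where $K:=2/q_0$. Thus, there is a constant $C_u$ such that
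\[
B_i\le C_uK^i\quad\text{for all }i .
\]

Any two cells of $H_v$ are joined by a chain of $O(\log m_v)$ cells. Harnack's inequality and \eqref{e.size} therefore give the crude bound $S_k\le\exp(Ck^{7/2})B_k$ for $k\ge1$. On the other hand, Lemma \ref{l.hub} gives $S_i\le B_i+\alpha_iS_{i+1}$ for large $i$. Iterating, we obtain
\[
S_i\le\sum_{l=i}^{k-1}\alpha_i\cdots\alpha_{l-1}B_l+\alpha_i\cdots\alpha_{k-1}S_k\quad\text{for }k>i .
\]
The last term tends to $0$ as $k\to\infty$, because $-\log(\alpha_i\cdots\alpha_{k-1})$ has order $k^4$. Once $i$ is so large that $\alpha_i\le1/(2K)$, we deduce that $S_i\le2C_uK^i$.

For each $v$, let $h_0(v)$ be some value of $u$ on $H_v$. Write $T$ for the transition operator of the skeleton walk. Lemmas \ref{l.hub} and \ref{l.mean} show that for large $i$,
\[
|Th_0-h_0|\le\delta_i:=(\alpha_{i+1}+\varepsilon_i)S_{i+2}\quad\text{on }V_i .
\]
The numbers $\delta_i$ are summable. Since each step of the walk raises the level by $1$, the functions $T^kh_0$ converge pointwise to a nonnegative harmonic function $h$, and $|h-h_0|\le\sum_{l\ge i}\delta_l$ on $V_i$ for large $i$. Also, $\osc_{H_v}u\le\alpha_iS_{i+1}\to0$. This proves \eqref{e.match}.

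Conversely, let $h$ be bounded and harmonic. We may assume that $0\le h\le1$. Let $u_k$ be the solution on $\Omega_k$ that equals $h(v)$ on the part of the boundary that lies in $H_v$, for each $v\in V_k$. Then $0\le u_k\le1$. Lemma \ref{l.mean} and downward induction on $i$ give
\[
|u_k-h(v)|\le\sum_{l=i}^{k-1}\varepsilon_l\quad\text{on }H_v
\]
whenever $v\in V_i$, $i$ is large, and $k>i$. A locally uniform subsequential limit of the $u_k$ is the required function $u$.

Finally, suppose that \eqref{e.match} holds. If $h$ is constant, then so is $u$, by comparison on $\Omega_k$ as $k\to\infty$. If $u$ is constant, then so is $h$, since $h(v)$ is an average of the values of $h$ on any later level.
\end{proof}

\section{Drift and the Liouville Property}\label{s.drift}

We now restrict attention to walks that are symmetric under the reflection $j\mapsto-j$. Write $(i,X_i)$ for the position of the skeleton walk at level $i$.

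\begin{Definition}
The skeleton walk has \defn{biases} $(\beta_i)_{i\ge0}$ if $q_+(v)-q_-(v)=\beta_i\sgn j$ for all $v=(i,j)\in V$, where $|\beta_i|<1$.
\end{Definition}

A positive bias pushes the walk away from the middle of the strip. Plateau $w$ lasts for about $5w^4$ steps. This is ample time for an unbiased walk to forget its position, but even a weak outward bias keeps the walk on one side for much longer. The next two propositions make this precise.

\begin{Proposition}\label{p.inward}
If there are infinitely many plateaus throughout which $\beta_i\le0$, then every nonnegative harmonic function on $V$ is constant.
\end{Proposition}

\begin{proof}
Let $w\ge2$ be such a plateau, and consider the $w^4$ steps that start at level $w^5$. These all take place within the plateau. The mean displacement from $j$ is $\beta_i\sgn j$ if $|j|<w$ and is $-\sgn j$ if $|j|=w$. This is a nonincreasing function of $j$.

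Run two walks $X$ and $X'$ from level $w^5$, with $X>X'$ initially, independently until they meet and together afterwards. Their difference is even and changes by at most $2$ in a step, so they cannot cross without meeting. Before they meet, the process $Z:=2w-(X-X')$ lies in $[0,2w]$, has nonnegative drift, and increases by $2$ with probability at least $q_0^2$. Hence $Z^2$ has drift at least $4q_0^2$. By optional stopping, the probability of not having met after $t$ steps is at most $w^2/(q_0^2t)$, whatever the starting points. Applying this to consecutive blocks of $\lceil2w^2/q_0^2\rceil$ steps, we see that the walks fail to meet within $w^4$ steps with probability at most $2e^{-\lambda w^2}$, where $\lambda>0$ depends only on $q_0$.

Let $\pi(v,y)$ be the transition probability from $v\in V_{w^5}$ to $y\in V_{w^5+w^4}$. The coupling shows that $|\pi(v,y)-\pi(v',y)|\le2e^{-\lambda w^2}$. Also, $\pi(v',y)\ge q_0^{2w}$, since $y$ can be reached from any position during the last $2w$ steps. Thus, a nonnegative harmonic function $h$ satisfies
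\[
\max_{V_{w^5}}h\le\bigl(1+2e^{-\lambda w^2}q_0^{-2w}\bigr)\min_{V_{w^5}}h .
\]
All values of $h$ on earlier levels lie between this minimum and this maximum. Letting $w\to\infty$ shows that $h$ is constant.
\end{proof}

\begin{Proposition}\label{p.outward}
If $\beta_i\ge W_i^{-1/4}$ for all large $i$, then there is a nonconstant bounded harmonic function on $V$.
\end{Proposition}

\begin{proof}
Start the walk at the root. We may generate it from independent signs $\xi_i$ with means $\beta_i$: if $X_i\ne0$, then the walk attempts the step $\xi_i\sgn X_i$, while if $X_i=0$, then it uses a separate fair coin. If the move from level $i$ is blocked, then $|X_{i+1}|=W_{i+1}-1$. Otherwise, $|X_{i+1}|\ge|X_i|+\xi_i$.

Suppose that $X_t=0$, where $t$ is large, and let $k:=\lfloor t/2\rfloor$. If no move from a level in $[k,t)$ is blocked, then $\sum_{k\le i<t}\xi_i\le0$. If the last such blocked move is from level $r$, then $\sum_{r<i<t}\xi_i\le-(W_k-1)$. In both cases, there is an $\ell$ with $W_t/2\le\ell\le t-k$ such that
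\[
\sum_{t-\ell\le i<t}\xi_i\le0 .
\]
Each of these signs has mean at least $W_t^{-1/4}$. Hoeffding's inequality and a sum over $\ell$ yield
\[
\Prob[X_t=0]\le t\exp\bigl(-W_t^{1/2}/4\bigr).
\]
This is summable in $t$, so almost surely $X_t$ is eventually positive or eventually negative.

Let $h(v)$ be the probability that the walk started at $v$ is eventually positive. This is a bounded harmonic function, and $h(0,0)=1/2$ by reflection symmetry. By L\'evy's zero--one law, $h(t,X_t)$ tends to $0$ or $1$ almost surely. Therefore $h$ is not constant.
\end{proof}

It remains to choose the profile. The resistance of a wire depends on $p$, and by mixing four different thicknesses along a wire, we can make the bias negative on any prescribed interval of exponents.

\begin{Theorem}\label{t.main}
Let $n\ge1$, $D\in(1,\infty]$, and $b>1$. The space $M$ is strongly $p$-Liouville for every $p\in(1,D)$. For every $G_\delta$ set $E\subseteq(1,\infty)$, there is a profile $c$ such that for all $p\in(1,D)$,
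\begin{itemize}
\item if $p\in E$, then every positive $p$-harmonic function on $M_c$ is constant, and
\item if $p\notin E$, then $M_c$ has a nonconstant bounded $p$-harmonic function.
\end{itemize}
If $n=1$, then $c$ takes only the values $1$, $b$, $b^2$, and $b^3$. If $n\ge2$, then $M_c$ has bounded geometry.
\end{Theorem}

\begin{proof}
The profile $c\equiv1$ gives biases $\beta_i=0$, so the first statement follows from Theorem \ref{t.linear} and Proposition \ref{p.inward}.

Write $z=z(p):=b^{-s}$. This defines a homeomorphism from $(1,\infty)$ onto $(0,1)$. Call a polynomial $F(z)=\sum_{l=0}^3a_lz^l$ \defn{admissible} if $F(1)=0$ and $|a_l|\le1/8$ for all $l$. We first explain how to use such a polynomial at a level $i\ge2$. At levels $0$ and $1$, we take $c\equiv1$.

Both bundles leaving $(i,0)$ receive $c\equiv1$. At $(i,j)$ with $j\ne0$, call the bundle with sign $\sgn j$ outward and the other one inward. On the inward bundle, let $c$ equal $1,b,b^2,b^3$ on four successive intervals of lengths $(\frac14+a_l)L_i+O(1)$, for $l=0,1,2,3$, before returning to $1$ on the last unit interval. On the outward bundle, do the same with $\frac14-a_l$. We take the endpoints of these intervals to be integers and use the same two functions throughout the level. If $n\ge2$, we interpolate between successive values over unit intervals by means of a fixed smooth, monotone step function. This ensures bounded geometry.

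The two resistances are then
\[
R_{\rm in},\,R_{\rm out}=L_i\Bigl(\frac{1+z+z^2+z^3}4\pm F(z)\Bigr)+O(1).
\]
Hence the bias at level $i$ is
\begin{equation}\label{e.bias}
\beta_i=\frac{R_{\rm in}-R_{\rm out}}{R_{\rm in}+R_{\rm out}}=\frac{4F(z)}{1+z+z^2+z^3}+O(1/L_i),
\end{equation}
uniformly in admissible $F$. The coefficient of $F(z)$ here is at least $1$.

Now write $z(E)=\bigcap_mO_m$, where the $O_m$ are decreasing open subsets of $(0,1)$. Cover each $O_m$ by countably many compact intervals $I$, each contained in an open interval $J\subseteq O_m$, so that no point belongs to infinitely many of the intervals $J$ for that $m$. List the pairs for all $m$ as $(I_k,J_k)$, $k=1,2,\dots$, allowing the list to be finite or empty. If $p\in E$, then $z(p)\in I_k$ for infinitely many $k$. If $p\notin E$, then $z(p)\in J_k$ for only finitely many $k$.

Choose $y_k<y_k'$ with $I_k\subset(y_k,y_k')$ and $[y_k,y_k']\subset J_k$. The polynomials
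\[
F_0(z):=\frac{1-z}8\quad\text{and}\quad F_k(z):=\frac{(1-z)(z-y_k)(z-y_k')}{24}
\]
are admissible. For $k\ge1$, the polynomial $F_k$ is negative on the compact set $I_k$ and positive on the compact set $K_k:=[0,1-1/k]\setminus J_k$. We may thus choose integers $2\le w_1<w_2<\cdots$ such that
\[
|F_k|\ge2w_k^{-1/4}\quad\text{on }I_k\cup K_k .
\]
Define the profile by using $F_k$ throughout plateau $w_k$, and $F_0$ at all remaining levels $i\ge2$.

Let $p<D$. If $p\in E$, then \eqref{e.bias} shows that $\beta_i<0$ throughout infinitely many of the plateaus $w_k$. By Proposition \ref{p.inward} and Theorem \ref{t.linear}, every positive $p$-harmonic function is constant. If $p\notin E$, then $z(p)\in K_k$ for all but finitely many $k$. Since also $F_0(z(p))>0$, it follows from \eqref{e.bias} that $\beta_i\ge W_i^{-1/4}$ for all large $i$. Proposition \ref{p.outward} and Theorem \ref{t.linear} then provide a nonconstant bounded $p$-harmonic function.
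\end{proof}

The case $E=\varnothing$ of the next two corollaries answers Question \ref{q.main}.

\begin{Corollary}\label{c.manifolds}
For each $n\ge2$, there is a complete $n$-manifold $(M,g)$ that is strongly $p$-Liouville for all $p\in(1,\infty)$ and has the following property. For every $\epsilon>0$ and every $G_\delta$ set $E\subseteq(1,\infty)$, there is a metric $g'$ with $g\le g'\le(1+\epsilon)g$ that is strongly $p$-Liouville for $p\in E$ and is not $p$-Liouville for $p\notin E$. Both metrics are locally conformally flat and have bounded geometry. In particular, for every $K>1$, neither the $n$-Liouville property nor the strong $n$-Liouville property is preserved by $K$-quasiconformal diffeomorphisms.
\end{Corollary}

\begin{proof}
In Theorem \ref{t.main}, take $D=\infty$ and $b^{6/(n-1)}=1+\epsilon$. The perturbed wires are conformal to round cylinders, so $g'$ is locally conformally flat. The dilatation of the identity map from $(M,g)$ to $(M,g')$ tends to $1$ as $\epsilon\to0$.
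\end{proof}

\begin{Corollary}\label{c.graphs}
There are mutually roughly isometric simple graphs $G_E$ of maximum degree at most $16$, indexed by the $G_\delta$ sets $E\subseteq(1,\infty)$, such that $G_E$ with unit conductances is strongly $p$-Liouville for $p\in E$ and is not $p$-Liouville for $p\notin E$.
\end{Corollary}

\begin{proof}
Take $n=1$, $D=\infty$, and $b=2$. Replace each edge of conductance $c\in\{1,2,4,8\}$ by $c$ parallel paths of length $2$. The resulting graph is roughly isometric to $M$. A $p$-harmonic function on it equals, at each new vertex, the mean of its values at the two neighbours. The equations at the old vertices are then those of $M_c$, multiplied by $2^{1-p}$.
\end{proof}

\begin{Remark}
A function is $p$-quasiharmonic if it is continuous and minimises energy up to a constant factor under compactly supported perturbations. In Corollary \ref{c.manifolds}, every $p$-harmonic function for $g'$ is $p$-quasiharmonic for $g$, with factor $(1+\epsilon)^{(n+p)/2}$. Thus, $(M,g)$ has no nonconstant positive $p$-harmonic function, yet has nonconstant bounded $p$-quasiharmonic functions with factor arbitrarily close to $1$. In the classification of \cite{BBS}, the Liouville classes for $p$-harmonic and $p$-quasiharmonic functions therefore differ for every $p$, both for positive and for bounded functions.
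\end{Remark}

\section{Optimality of the Examples}\label{s.optimal}

Theorem \ref{t.main} places two restrictions on the exponents: $E$ must be a $G_\delta$ set, and $p$ must be less than the growth exponent $D$. Both are necessary.

\begin{Proposition}\label{p.gdelta}
For every complete, connected Riemannian manifold, and for every network, the set of $p\in(1,\infty)$ for which it is $p$-Liouville is a $G_\delta$ set.
\end{Proposition}

\begin{proof}
Let $B(k)$ be the ball of radius $k$ about a fixed point. Let $Y_k$ be the set of $p\in[1+1/k,k]$ for which some $p$-harmonic function $u$ with values in $[0,1]$ satisfies
\begin{equation}\label{e.nonconstant}
\inf_{a\in\R}\int_{B(k)}|u-a|\ge1/k .
\end{equation}
The $p$-Liouville property fails exactly on $\bigcup_kY_k$, so it suffices to show that $Y_k$ is closed. Suppose that $p_j\in Y_k$ tend to $p$, with corresponding functions $u_j$. On a network, any pointwise subsequential limit of the $u_j$ shows that $p\in Y_k$.

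On a manifold, we use Caccioppoli's inequality $\int\eta^{p_j}|\nabla u_j|^{p_j}\le p_j^{p_j}\int|\nabla\eta|^{p_j}$, valid for smooth $\eta\ge0$ of compact support. It bounds the energies of the $u_j$ uniformly on compact sets. Along a subsequence, $u_j$ therefore converges to some $u$ almost everywhere, and weakly in $W^{1,q}_{\rm loc}$ for every $q\in(1,p)$. This limit satisfies \eqref{e.nonconstant}. Using lower semicontinuity for the exponent $q$ and H\"older's inequality, and then letting $q\uparrow p$, we obtain
\[
\int\eta|\nabla u|^p\le\liminf_j\int\eta|\nabla u_j|^{p_j}.
\]
In particular, $u\in W^{1,p}_{\rm loc}$.

For smooth $f$, test the equation for $u_j$ against $\eta(f-u_j)$. Convexity and H\"older's inequality give
\[
\int\eta|\nabla u_j|^{p_j}\le\int\eta|\nabla f|^{p_j}+C_\eta\,\bigl\|(f-u_j)\nabla\eta\bigr\|_{p_j},
\]
where $C_\eta$ does not depend on $j$ or $f$. Letting $j\to\infty$ yields the same inequality for $u$ and $p$. Given a smooth $\chi$ of compact support, choose $\eta=1$ near that support and let $f\to u+\chi$ in $W^{1,p}_{\rm loc}$. The last term tends to $0$, whence $\int\eta|\nabla u|^p\le\int\eta|\nabla(u+\chi)|^p$. Thus, $u$ satisfies \eqref{e.weak}. It has a continuous representative \cite{Serrin}, so $p\in Y_k$.
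\end{proof}

The second restriction is explained by the well-known volume criterion for $p$-parabolicity; see, e.g., \cite{CHS}. We recall the argument in the form that we need.

\begin{Proposition}\label{p.parabolic}
Suppose that the balls of radius $r$ about some point of a complete, connected manifold or a network have volume $O(r^D)$. Then it is strongly $p$-Liouville for every $p>1$ with $p\ge D$.
\end{Proposition}

\begin{proof}
Let $u$ be positive and $p$-harmonic, and let $\eta\ge0$ be Lipschitz with compact support. Testing \eqref{e.weak} against $\eta^pu^{1-p}$ gives
\[
\int\eta^p|\nabla\log u|^p\le\Bigl(\frac p{p-1}\Bigr)^p\int|\nabla\eta|^p .
\]
Let $\eta$ be the truncation to $[0,1]$ of $2-\log d/\log r$, where $d$ is the distance to the given point. Summing over dyadic annuli shows that the right side is $O\bigl((\log r)^{1-p}\bigr)$. Letting $r\to\infty$, we conclude that $\nabla u=0$.
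\end{proof}

Consequently, for each $p$, no bi-Lipschitz class with volume growth $O(r^p)$ exhibits instability. By Proposition \ref{p.volume} and Theorem \ref{t.main}, instability does occur with growth $O(r^{p+\delta})$ for every $\delta>0$.

\begin{Remark}
When $E=\varnothing$, the two metrics may even be taken asymptotic to one another at infinity. In the proof of Theorem \ref{t.main}, replace $b$ on plateau $w$ by $b_w:=1+(b-1)w^{-1/8}$. The result is still a profile in the sense of Definition \ref{d.profile}, and it tends to $1$ at infinity. For each $p$, the quantity $F_0(b_w^{-s})$ has order $w^{-1/8}$, so \eqref{e.bias} shows that Proposition \ref{p.outward} still applies.
\end{Remark}

\end{document}
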